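\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\pp}{\mathfrak p}
\newcommand{\un}[1]{\underline{#1}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\erf}{erf}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\begin{document}
\title{The Mayer series of dipolar fluids: Convergence and existence of the dielectric constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study classical fluids of particles with a dipole moment and a repulsive core, such as
dipolar hard spheres and the Stockmayer fluid. Although the pair potential is not integrable,
we prove that at every temperature the Mayer and virial series converge at low density.
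The partition function has no zeros in a disc of activities which is the same for all containers.
We also prove that the linear response and the fluctuations of the polarization in a large
sample of any shape obey macroscopic electrostatics, with a dielectric constant which is
analytic in the activity and independent of the shape. The results rest on an extension of
the Penrose--Ruelle theorem. For potentials which are invariant under reversal of all moments,
the $L^1$ norm of the long range part can be replaced by an operator norm.
\end{abstract}

\section{Introduction}

The Mayer series expresses the pressure of a classical gas as a power series in the activity.
Penrose \cite{P63} and Ruelle \cite{R63} proved that it converges if the pair potential is stable
and absolutely integrable at infinity. See \cite{LP64} for the virial series and \cite{PY17} for
improved bounds. The interaction of two dipoles decays like $r^{-3}$ and just fails to be
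integrable. It is not screened \cite{Pa79,FS81}, and the response of a sample to an applied
field depends on its shape, however large the sample is.

This paper treats the standard models of dipolar fluids, in which point dipoles move in the
continuum and repel each other at short distances. We do not truncate or smooth the interaction.
Theorem \ref{thm:zero} gives a disc of activities in which the partition function has no zeros,
for any container. It applies to every long range potential which changes sign when one moment is
reversed and which is bounded as an operator. Theorem \ref{thm:limit} shows that the pressure and
the correlations have analytic thermodynamic limits, so that the Mayer and virial series converge.
Theorem \ref{thm:diel} shows that dipolar fluids satisfy the hypotheses at every temperature,
and that they have a dielectric constant: a single analytic function $\varepsilon(z)$ determines,
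through the equations of electrostatics, the linear response of samples of all shapes.

For these fluids the existence of a shape independent free energy at real parameters is due to
Banerjee, Griffiths, and Widom \cite{BGW98}, following \cite{G68,FP78}. Analyticity has been known
for dipoles on a lattice or with a smoothed interaction. Gaw\c{e}dzki and Kupiainen \cite{GK84}
proved that the Mayer series of the lattice dipole gas converges, and that its scaling limit is
Gaussian with an analytic coefficient. Brydges and Yau \cite{BY90} proved analyticity of the
pressure in the continuum. For further results on these models see \cite{DH92,D09,Le13,CD24}.
The proofs of analyticity use a renormalization group analysis of a translation invariant
Gaussian field. The class of perturbations in \cite{BY90} is large, and it may be possible to adapt
it to a hard core on a torus. But we know of no earlier proof of convergence for dipolar hard
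spheres or the Stockmayer fluid, and of no zero free region which is valid for all containers.
Theorems \ref{thm:zero} and \ref{thm:limit} also cover oscillating interactions of RKKY type,
whose derivatives decay no faster than the potential itself.

The shape independence of the dielectric constant was derived on the level of formal expansions
by Nienhuis and Deutch \cite{ND71} and by H{\o}ye and Stell \cite{HS74}, see also \cite{AB00}.
Brydges and Martin list more definitive results on the dielectric constant of dipole systems among
the open questions of their review \cite[Section I.A]{BM99}. Theorem \ref{thm:diel} provides such
a result at low density. Applied fields of order one pose a different problem, which is discussed
in \cite{L22} and, for lattice dipoles, in \cite{F26}. We do not consider it here.

The proof of convergence uses no decomposition into scales. We group the particles into clusters
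according to the short range forces. The weight of a cluster does not change when all of its
moments are reversed, so terms which are odd in the long range field, and in particular linear
terms, do not occur. Each cluster is then a complex superposition of weakly polarizable centers,
and the long range interaction of such centers is a determinant, which is controlled by an operator
norm. Positive mixtures of Gaussians have been used in a similar way for gradient fields
\cite{BK07,BS12}. We then remove one cell at a time, as in Dobrushin's treatment of polymer models
\cite{Do96}. The determinant is a many body interaction for which we have no absolutely summable
expansion. In its place we carry a Harnack inequality through the induction.

The reversal symmetry is essential for our argument. For magnetic moments it is time reversal and
always holds. For electric moments it holds in the usual models, but not for molecules such as
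water, about which we make no claim.

\section{Model and Statement of Results}

Let $(\mathcal S,\sigma)$ be a probability space of internal states with a measure preserving
involution $\omega\mapsto\bar\omega$, which we call reversal. A particle is a point
$x=(q,\omega)\in\R^d\times\mathcal S$. We write
$$
\bar x:=(q,\bar\omega),\qquad dx:=dq\,\sigma(d\omega),\qquad \br q:=1+|q|,
$$
and $\un\Lambda:=\Lambda\times\mathcal S$ for $\Lambda\subset\R^d$. Let $v(x,y)$ be a pair
potential, in which the inverse temperature is included. For a bounded measurable set $\Lambda$ and
a bounded measurable complex function $\zeta$ we define
\begin{equation}\label{eq:Z}
Z_\Lambda(\zeta):=\sum_{n=0}^\infty\frac1{n!}\int_{\un\Lambda^n}
e^{-\sum_{k<l}v(x_k,x_l)}\prod_{k=1}^n\zeta(x_k)\,dx_k .
\end{equation}
For constant $\zeta=z$ this is the grand canonical partition function at activity $z$.

We divide $\R^d$ into the cells $\Delta_i:=i+[0,1)^d$, $i\in\Z^d$. The number of particles of a
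configuration in $\un\Delta_i$ is denoted by $n_i$, and the number of cells which meet $\Lambda$ by
$N(\Lambda)$. A measurable function $h$ is called odd if $h(\bar x)=-h(x)$, and we set
$$
\|h\|^2:=\sum_{i\in\Z^d}\ \sup_{x\in\un\Delta_i}|h(x)|^2 .
$$
Finally, $D_r:=\{z\in\C\,|\,|z|<r\}$.

\medskip
\noindent{\bf Hypothesis (H)} We have $v=u+w$, where $u$ and $w$ are symmetric measurable functions
with values in $\R\cup\{+\infty\}$ and $\R$, respectively, and the following holds.
\begin{itemize}
\item[(i)] $u(\bar x,\bar y)=u(x,y)$ and $w(\bar x,y)=-w(x,y)$.
\item[(ii)] There is a $K\ge1$ such that for every choice of points $x_i,y_i\in\un\Delta_i$,
$i\in\Z^d$, the matrix $(w(x_i,y_j))_{i,j}$ has norm at most $K$ on $\ell^2(\Z^d)$.
\item[(iii)] Let $u_{ij}$ be the supremum of $\min(1,|u|)$ on $\un\Delta_i\times\un\Delta_j$.
Then $C_u:=\sup_i\sum_ju_{ij}$ is finite. There is a $B\ge0$ such that for all $n$ and all
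$x_1,\dots,x_n$
\begin{equation}\label{eq:super}
\sum_{k<l}u(x_k,x_l)\ge4K\sum_in_i^2-Bn .
\end{equation}
\end{itemize}

No decay of $w$ is assumed beyond (ii), and no translation invariance. We set
\begin{equation}\label{eq:z0}
z_0:=\frac{e^{-K/2-B-1}}{96+128\,C_u},
\end{equation}
a value which we have not tried to optimize.

\begin{theorem}\label{thm:zero}
Suppose that (H) holds. Let $\Lambda$ be bounded and measurable, and let $z\in D_{z_0}$.
\begin{itemize}
\item[(i)] $Z_\Lambda(z)\ne0$, and the analytic logarithm which vanishes at $z=0$ satisfies
$|\log Z_\Lambda(z)|\le N(\Lambda)\log2$.
\item[(ii)] If $h$ is odd and $\|h\|<\infty$, then
$|Z_\Lambda(ze^h)|\le e^{\|h\|^2/(2K)}|Z_\Lambda(z)|$.
\item[(iii)] If $\varphi$ is measurable, $|\varphi|\le1$, and $\varphi$ vanishes outside of $m$
cells, then $|Z_\Lambda(z(1+\varphi))|\le3^m|Z_\Lambda(z)|$.
\end{itemize}
\end{theorem}

For the thermodynamic limit we add a decay condition. It allows $w$ to be non-integrable.

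\medskip
\noindent{\bf Hypothesis (D)} The functions $u$ and $w$ are translation invariant. There are
$C<\infty$ and $\alpha\in(0,d]$ such that for $x=(q,\omega)$ and $y=(q',\omega')$
$$
|w(x,y)|\le C\br{q-q'}^{-d},\qquad\min(1,|u(x,y)|)\le C\br{q-q'}^{-d-\alpha}.
$$

By a shape we mean a bounded open set $\Omega\subset\R^d$ which contains the origin. We consider
the containers $L\Omega$ with $L\ge1$.

\begin{theorem}\label{thm:limit}
Suppose that (H) and (D) hold, and let $\varphi$ be as in Theorem \ref{thm:zero} (iii). Then
$$
p(z):=\lim_{L\to\infty}\frac{\log Z_{L\Omega}(z)}{|L\Omega|}\qquad\text{and}\qquad
\lim_{L\to\infty}\frac{Z_{L\Omega}(z(1+\varphi))}{Z_{L\Omega}(z)}
$$
exist locally uniformly on $D_{z_0}$ and do not depend on the shape $\Omega$. The Mayer series
$p(z)=\sum_{n\ge1}b_nz^n$ converges on $D_{z_0}$, and $|b_n|\le z_0^{-n}\log2$. The virial series,
that is, the expansion of $p$ in powers of the density $\rho=zp'(z)$, has a positive radius of
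convergence.
\end{theorem}

Here $p$ is the pressure divided by the temperature. The second limit is the generating functional
of the correlation functions.

We now turn to dipoles. Let $d=3$, let $\sigma$ be the uniform measure on the unit sphere
$\mathcal S$, and let $\bar\omega=-\omega$. With $r=|q-q'|$ and $e=(q-q')/r$ we set
\begin{equation}\label{eq:dip}
v(x,y):=\beta v_0(x,y)+\beta\mu^2\,\frac{\omega\cdot\omega'-3(\omega\cdot e)(\omega'\cdot e)}{r^3},
\end{equation}
and $v:=+\infty$ for $r=0$. The inverse temperature $\beta>0$ and the dipole moment $\mu>0$ are
arbitrary.

\medskip
\noindent{\bf Hypothesis (P)} The function $v_0$ is symmetric, measurable, and bounded below, with
the value $+\infty$ allowed. It is invariant under translations, rotations, and reversal of both
particles. There are positive constants $c,C,\alpha$ such that $v_0\ge cr^{-3-\alpha}$ for small
$r$ and $|v_0|\le Cr^{-3-\alpha}$ for large $r$.

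\medskip
A hard core gives dipolar hard spheres, and the Lennard-Jones potential gives the Stockmayer fluid.
Soft spheres and hard spherocylinders with a central axial dipole are included as well.

Let $\Pi$ be the orthogonal projection onto the gradient fields in $L^2(\R^3;\C^3)$, that is, the
Fourier multiplier $kk^T/|k|^2$. A polarization density $P$ generates the field $-4\pi\Pi P$.
Functions on $\Omega$ are extended by zero, and we write $(f,g):=\int f\cdot g\,dq$, without complex
conjugation. Given a bounded measurable $E:\Omega\to\C^3$, we apply the field
\begin{equation}\label{eq:field}
E_L(q):=L^{-3/2}E(q/L),\qquad\text{and set}\quad h_L(x):=\beta\mu\,\omega\cdot E_L(q).
\end{equation}
At this strength the induced polarization and its thermal fluctuations have the same order.

\begin{theorem}\label{thm:diel}
Suppose that (P) holds. Then the potential \eqref{eq:dip} satisfies (H), with a constant
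$K\ge8\pi\beta\mu^2$, and (D). There is an analytic function
$$
\varepsilon(z)=1+4\pi\chi(z)=1+\tfrac{4\pi}3\beta\mu^2z+O(z^2)
$$
on $D_{z_0}$, with $|\varepsilon-1|\le1/2$, such that for every shape $\Omega$, every $E$, and
every $z\in D_{z_0}$
\begin{equation}\label{eq:response}
\lim_{L\to\infty}\frac{Z_{L\Omega}(ze^{h_L})}{Z_{L\Omega}(z)}=\exp\Big(\frac\beta2\,(E,P)\Big),
\end{equation}
where $P\in L^2(\Omega;\C^3)$ is the unique solution of
\begin{equation}\label{eq:maxwell}
P=\chi(z)\,(E-4\pi\Pi P)\quad\text{in }\Omega .
\end{equation}
\end{theorem}

Equation \eqref{eq:maxwell} describes a body $\Omega$ of dielectric constant $\varepsilon(z)$,
surrounded by vacuum, in the applied field $E$. The series for $\chi$ is given in \eqref{eq:chi}.
We write the solution as $P=\mathcal X_\Omega E$, where
$$
\mathcal X_\Omega:=\chi\,(1+4\pi\chi\Pi_\Omega)^{-1},\qquad\Pi_\Omega:=1_\Omega\Pi1_\Omega .
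$$

\begin{corollary}\label{cor:clt}
Suppose that (P) holds, let $0<z<z_0$, and let $E,f:\Omega\to\R^3$ be bounded and measurable. In the
Gibbs measure in $L\Omega$ with applied field $E_L$, the polarization
$L^{-3/2}\sum_k\mu\,\omega_k\cdot f(q_k/L)$ converges in law, with all moments, to a Gaussian with
mean $(f,\mathcal X_\Omega E)$ and variance $\beta^{-1}(f,\mathcal X_\Omega f)$. If $\Omega$ is a
ball and $E=0$, the total moment $M=\sum_k\mu\,\omega_k$ satisfies
\begin{equation}\label{eq:kirkwood}
\lim_{L\to\infty}\frac{4\pi\beta\,\mathbb E|M|^2}{9\,|L\Omega|}=\frac{\varepsilon-1}{\varepsilon+2}.
\end{equation}
\end{corollary}

Equation \eqref{eq:kirkwood} is the classical fluctuation formula for a sphere in vacuum, see
\cite{K39}.

\section{Outline of the Proof}

Sections \ref{sec:poly}--\ref{sec:max} prepare the proof of Theorem \ref{thm:zero}. In Section
\ref{sec:poly} we expand the short range potential $u$ and leave $w$ in the exponent. This gives a
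dilute gas of polymers which interact through $w$. In Section \ref{sec:sym} we use the reversal
symmetry to replace this interaction by a determinant, at the price of one complex variable for each
polymer. Section \ref{sec:max} contains a general theorem on polymer gases with a holomorphic many
body interaction.

Theorem \ref{thm:zero} gives bounds which are uniform in the volume. By Vitali's theorem, the limits
in Theorems \ref{thm:limit} and \ref{thm:diel} therefore need only be established for each Taylor
coefficient separately, with no control of the dependence on the order. This is done in Section
\ref{sec:graphs}. The proofs are completed in Section \ref{sec:main}. In Appendix A we verify the
hypotheses for dipolar and RKKY interactions. The results which we quote are stated in Appendix B.

\section{Polymer Representation}\label{sec:poly}

In this section and the next we assume (H) and fix $\Lambda$. Let $I$ be the set of $i$ such that
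$\Delta_i$ meets $\Lambda$. For $V\subset I$ we set
$\Lambda_V:=\Lambda\cap\bigcup_{i\in V}\Delta_i$. For finite configurations $\xi=(x_k)$ and
$\xi'=(y_l)$ we write
\begin{gather*}
U(\xi):=\sum_{k<l}u(x_k,x_l),\qquad U(\xi,\xi'):=\sum_{k,l}u(x_k,y_l),\qquad
W(\xi,\xi'):=\sum_{k,l}w(x_k,y_l),\\
h(\xi):=\sum_kh(x_k),\qquad t(\xi):=\Big(\sum_in_i^2\Big)^{1/2}.
\end{gather*}

\begin{lemma}\label{lem:bilinear}
For finitely many points $x_k,y_l$ and complex numbers $a_k,b_l$ we have
$$
\Big|\sum_{k,l}a_kb_l\,w(x_k,y_l)\Big|\le K\Big(\sum_iA_i^2\Big)^{1/2}\Big(\sum_jB_j^2\Big)^{1/2},
$$
where $A_i:=\sum_{x_k\in\un\Delta_i}|a_k|$ and $B_j:=\sum_{y_l\in\un\Delta_j}|b_l|$.
\end{lemma}

\begin{proof}
In each cell with $A_i>0$ choose one of the points $x_k$ at random, with probability $|a_k|/A_i$,
and give it the coefficient $A_ia_k/|a_k|$. Do the same, independently, for the $y_l$. By (H)(ii)
the resulting bilinear sum obeys the stated bound, and its expectation is the sum on the left.
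\end{proof}

In particular $|W(\xi,\xi)|\le Kt(\xi)^2$ and $|w(x,x)|\le K$. Together with \eqref{eq:super} this
shows that $v$ is stable, so that \eqref{eq:Z} converges absolutely.

A polymer with support $X\subset I$, $X\neq\emptyset$, is a collection $\gamma=(\xi_i)_{i\in X}$,
where $\xi_i$ is a nonempty tuple of particles in $\un\Lambda\cap\un\Delta_i$. We denote the space of
these by $\Gamma_X$, and we also regard $\gamma$ as one configuration. On the tuples of length
$n\ge1$ in the cell $i$ we define the measure
$$
\lambda_i(d\xi):=\frac1{n!}\prod_{k=1}^n\zeta(x_k)\,e^{w(x_k,x_k)/2}\,dx_k ,
$$
and on $\Gamma_X$ we define
\begin{equation}\label{eq:nu}
\nu_X^\zeta(d\gamma):=\Big[\sum_G\prod_{ij\in G}\big(e^{-U(\xi_i,\xi_j)}-1\big)\Big]
\prod_{i\in X}e^{-U(\xi_i)}\lambda_i(d\xi_i).
\end{equation}
The sum is over the connected graphs with vertex set $X$, and it equals one if $|X|=1$.

\begin{lemma}\label{lem:poly}
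Let $|\zeta|\le2z_0$. Then for all $i\in I$
\begin{equation}\label{eq:small}
\sum_{X\ni i}4^{|X|}\int e^{4Kt(\gamma)^2}\,|\nu_X^\zeta|(d\gamma)\le\frac16 .
\end{equation}
If $\|h\|<\infty$ and $V\subset I$, then
\begin{equation}\label{eq:poly}
Z_{\Lambda_V}(\zeta e^h)=\sum_{\{X_1,\dots,X_r\}}\int
\exp\Big(-\frac12\sum_{a,b=1}^rW(\gamma_a,\gamma_b)+\sum_{a=1}^rh(\gamma_a)\Big)
\prod_{a=1}^r\nu^\zeta_{X_a}(d\gamma_a).
\end{equation}
The sum is over all sets of disjoint nonempty subsets of $V$, including the case $r=0$.
\end{lemma}

\begin{proof}
In \eqref{eq:nu} we may assume that all $U(\xi_i)$ are finite. Put
$b_i:=U(\xi_i)-4Kn_i^2+Bn_i$. By \eqref{eq:super} we have $b_i\ge0$, and
$\sum_{\{i,j\}\subset Y}U(\xi_i,\xi_j)\ge-\sum_{i\in Y}b_i$ for every $Y\subset X$. Moreover
$1-e^{-|U(\xi_i,\xi_j)|}\le n_in_ju_{ij}$. The tree bound, Theorem \ref{thm:tree}, gives
$$
e^{4Kt(\gamma)^2}|\nu_X^\zeta|(d\gamma)\le\sum_{\mathsf T}\prod_{ij\in\mathsf T}u_{ij}
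\prod_{i\in X}n_i^{d_i}e^{Bn_i}|\lambda_i|(d\xi_i),
$$
where $\mathsf T$ runs over the trees on $X$ and $d_i$ is the degree of $i$ in $\mathsf T$. Using
$n^k\le k!\,e^n$ and \eqref{eq:z0} we find
$$
\int n_i^ke^{Bn_i}|\lambda_i|(d\xi_i)\le k!\,\eta,\qquad
\eta:=\exp\big(2z_0e^{K/2+B+1}\big)-1\le\frac1{24+32C_u}.
$$
Let $r\ge2$. There are $(r-2)!/\prod_k(d_k-1)!$ trees on $\{1,\dots,r\}$ with degrees
$d_1,\dots,d_r$. We sum over the cells of $X\setminus\{i\}$, beginning at the leaves, and obtain
$$
\sum_{X\ni i,\ |X|=r}\int e^{4Kt^2}d|\nu_X^\zeta|
\le\frac{\eta^rC_u^{r-1}}{r-1}\sum_{\substack{d_1+\dots+d_r=2r-2\\ d_k\ge1}}\ \prod_kd_k
\le\eta^r(8C_u)^{r-1}.
$$
Here we used that $\prod_kd_k\le2^{r-2}$ and that there are at most $2^{2r-3}$ terms. The final bound
also holds for $r=1$. Hence the left side of \eqref{eq:small} is at most
$4\eta/(1-32C_u\eta)\le1/6$.

To prove \eqref{eq:poly}, sort the particles in \eqref{eq:Z} by cells and write
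$\sum_{k<l}w(x_k,x_l)=\frac12W(\xi,\xi)-\frac12\sum_kw(x_k,x_k)$. Expand the product of
$1+(e^{-U(\xi_i,\xi_j)}-1)$ over the pairs of occupied cells into graphs, and let $X_1,\dots,X_r$ be
the vertex sets of the connected components. The integrals converge absolutely by \eqref{eq:small},
Lemma \ref{lem:bilinear}, and the inequality $|h(\xi)|\le\|h\|\,t(\xi)$.
\end{proof}

\section{Reversal Symmetry}\label{sec:sym}

In this section $\zeta=z\in D_{z_0}$ is constant and $h$ is odd, with $\|h\|<\infty$. By (H)(i), the
measure $\nu^z_X$ is invariant under the reversal $\gamma\mapsto\bar\gamma$ of all particles of the
polymer. We use this to rewrite \eqref{eq:poly}.

Let $\gamma_1,\dots,\gamma_r$ have disjoint supports. We set
$$
t_a:=t(\gamma_a),\qquad J_{ab}:=\frac{W(\gamma_a,\gamma_b)}{t_at_b},\qquad
g_a:=\frac{h(\gamma_a)}{t_a}.
$$
Given $c\in\C^r$, assign to every particle of $\gamma_a$ the coefficient $c_a/t_a$. Since the supports
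are disjoint, the numbers $A_i$ of Lemma \ref{lem:bilinear} satisfy $\sum_iA_i^2=|c|^2$. By the
Cauchy--Schwarz inequality, $|g_a|^2\le\sum_{i\in X_a}\sup_{\un\Delta_i}|h|^2$. Therefore
\begin{equation}\label{eq:Jg}
\|J\|\le K,\qquad|g|\le\|h\| .
\end{equation}

A marked polymer is a pair $\pp=(\gamma,s)$ with $s\in D_1$. A family $Q=\{\pp_1,\dots,\pp_r\}$ is a
set of marked polymers with disjoint supports. With $S:=(2K)^{-1}{\rm diag}(s_1,\dots,s_r)$ we have
$\|SJ\|\le1/2$, and we define
\begin{equation}\label{eq:PhiF}
\Phi(Q):=-\tfrac12\Tr\log(1+SJ),\qquad F^h(Q):=\exp\Big(\tfrac12\,g\cdot(1+SJ)^{-1}Sg\Big).
\end{equation}
The logarithm is given by its power series, and $\Phi(\emptyset):=0$, $F^h(\emptyset):=1$. The power
series also show that $\Phi$ and $F^h$ do not change if a polymer with mark $s_a=0$ is deleted.
From $\partial_{s_a}\Phi=-(4K)^{-1}[J(1+SJ)^{-1}]_{aa}$ and \eqref{eq:Jg} we get
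\begin{equation}\label{eq:bounds}
|\partial_{s_a}\Phi|\le\tfrac12,\qquad|F^h|\le e^{\|h\|^2/(2K)} .
\end{equation}
These bounds do not depend on the number of polymers. In contrast, the field which the other polymers
exert on $\gamma_a$ in \eqref{eq:poly} is in general not bounded uniformly in $r$.

For $t>0$ we define a complex measure on the circle $|s|=1/2$ by
$$
m_t(ds):=\sum_{k=0}^\infty\frac{(2Kt^2/s)^k}{(2k-1)!!}\,\frac{ds}{2\pi is},
$$
where $(-1)!!=1$. By Cauchy's formula and the inequality $(2k-1)!!\ge k!$,
\begin{equation}\label{eq:mt}
(2k-1)!!\int\Big(\frac s{2K}\Big)^km_t(ds)=t^{2k},\qquad\|m_t\|\le e^{4Kt^2},
\end{equation}
where the norm of a measure is its total variation. We set
$\pi_X(d\pp):=\nu_X^z(d\gamma)\,m_{t(\gamma)}(ds)$.

\begin{lemma}\label{lem:det}
We have $\sum_{X\ni i}4^{|X|}\|\pi_X\|\le1/6$ for all $i\in I$. For $V\subset I$,
\begin{equation}\label{eq:det}
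Z_{\Lambda_V}(ze^h)=\sum_{\{X_1,\dots,X_r\}}\int(F^he^\Phi)(\{\pp_1,\dots,\pp_r\})
\prod_{a=1}^r\pi_{X_a}(d\pp_a),
\end{equation}
with the same sum as in \eqref{eq:poly}.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{eq:small} and \eqref{eq:mt}. Fix $\gamma_1,\dots,\gamma_r$ and
write, in multi-index notation,
$$
\Psi(\tau):=\exp\big(-\tfrac12\tau\cdot J\tau+g\cdot\tau\big)=\sum_{k}c_k\tau^k,\qquad\tau\in\R^r .
$$
The integrand in \eqref{eq:poly} is $\Psi(t_1,\dots,t_r)$. Since $w$ and $h$ are odd, replacing
$\gamma_a$ by $\bar\gamma_a$ has the same effect on it as replacing $t_a$ by $-t_a$. As each
$\nu^z_{X_a}$ is invariant, we may replace the integrand by
\begin{equation}\label{eq:even}
2^{-r}\sum_\pm\Psi(\pm t_1,\dots,\pm t_r)=\sum_kc_{2k}\prod_at_a^{2k_a}.
\end{equation}
Now let the $s_a$ be small and positive, and let the $\tau_a$ be independent centered Gaussians with
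variances $s_a/(2K)$. The Gaussian integral gives $\mathbb E\Psi(\tau)=F^he^\Phi$. For small $s$ we
may also integrate the power series term by term, because
$\sum_k|c_k\tau^k|\le\exp(\frac12\sum|J_{ab}\tau_a\tau_b|+\sum|g_a\tau_a|)$. Thus
$$
F^he^\Phi=\sum_kc_{2k}\prod_a(2k_a-1)!!\,\Big(\frac{s_a}{2K}\Big)^{k_a}.
$$
The right side is therefore the Taylor series of the left side, which is holomorphic on $D_1^r$. So the
identity holds on $D_1^r$, with uniform convergence for $|s_a|=1/2$. We integrate it against
$\prod_am_{t_a}(ds_a)$. By \eqref{eq:mt} the result is \eqref{eq:even}.
\end{proof}

\section{A Maximum Principle for Polymer Gases}\label{sec:max}

In this section $I$ is any finite set, and $\Gamma_X$ is any measurable space for each nonempty
$X\subset I$. Marked polymers and families are defined as in Section \ref{sec:sym}.

\begin{definition}
A complex function $F$ on families is called admissible if it is bounded, if for fixed supports it is
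measurable and is holomorphic in the marks, and if it does not change when a polymer with mark $0$ is
deleted. It is called positive if in addition $\re F>0$ everywhere.
\end{definition}

Let $\Phi$ be admissible, and let $\pi_X$ be complex measures on $\Gamma_X\times\{|s|=1/2\}$. For
$V\subset I$ and a family $Q$ whose supports do not meet $V$ we define
$$
\Xi_V[F](Q):=\sum_{\{X_1,\dots,X_r\}}\int(Fe^\Phi)(Q\cup\{\pp_1,\dots,\pp_r\})
\prod_{a=1}^r\pi_{X_a}(d\pp_a),
$$
where the $X_a$ are disjoint nonempty subsets of $V$. We write $\Xi_V:=\Xi_V[1]$ and
$F_V:=\Xi_V[F]/\Xi_V$. The next theorem says that the complex average $F_V$ behaves on admissible
functions like an average with respect to a probability measure.

\begin{theorem}\label{thm:max}
Suppose that $|\partial_s\Phi|\le1/2$ for every mark $s$ of every family, and that
\begin{equation}\label{eq:KP}
\sum_{X\ni i}4^{|X|}\|\pi_X\|\le\frac16\qquad\text{for all }i\in I .
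\end{equation}
Then the following holds for all $V\subset I$ and all families $Q$ whose supports do not meet $V$.
\begin{itemize}
\item[(a)] $\Xi_V(Q)\ne0$, and $\re F_V(Q)>0$ for positive $F$.
\item[(b)] For $i\in V$ and positive $F$,
$$
\Big|\frac{\Xi_V(Q)}{\Xi_{V\setminus i}(Q)}-1\Big|\le\frac12,\qquad
|F_V(Q)-F_{V\setminus i}(Q)|\le\frac12\re F_{V\setminus i}(Q).
$$
\item[(c)] $|F_V(Q)|\le\sup|F|$ for admissible $F$.
\end{itemize}
\end{theorem}

We first derive two consequences of (a).

\begin{lemma}\label{lem:insert}
Under the hypotheses of Theorem \ref{thm:max}, suppose that (a) holds for a set $V$ and all $Q$. Then
so does (c). Moreover, let $\pp=(\gamma,s)$ have $|s|=1/2$ and a support $X$ which meets neither $V$
nor the supports of $Q$. Then for positive $F$
\begin{equation}\label{eq:insert}
|\Xi_V(Q\cup\pp)|\le2|\Xi_V(Q)|,\qquad|F_V(Q\cup\pp)-F_V(Q)|\le2\re F_V(Q).
\end{equation}
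\end{lemma}

\begin{proof}
The map $F\mapsto F_V(Q)$ is linear and sends $1$ to $1$. If $c>\sup|F|$ and $\theta\in\R$, then
$c-e^{i\theta}F$ is positive, so $\re(e^{i\theta}F_V(Q))<c$. This gives (c).

Put $\pp_s:=(\gamma,s)$ for $s\in D_1$. The function $s\mapsto\Xi_V[F](Q\cup\pp_s)$ is holomorphic on
$D_1$ and equals $\Xi_V[F](Q)$ at $s=0$. For fixed $s$ define
$G(Q'):=\partial_s\Phi(Q''\cup\pp_s)$, where $Q''$ is obtained from the family $Q'$ by deleting the
polymers which meet $X$. Then $G$ is admissible, $|G|\le1/2$, and
$$
\partial_s\Xi_V(Q\cup\pp_s)=G_V(Q\cup\pp_s)\,\Xi_V(Q\cup\pp_s).
$$
By (c) we get $|\Xi_V(Q\cup\pp_s)|\le e^{|s|/2}|\Xi_V(Q)|$, which implies the first inequality. By (a),
the function $s\mapsto F_V(Q\cup\pp_s)$ is holomorphic on $D_1$ with positive real part. The second
inequality is then \eqref{eq:harnack} at $|s|=1/2$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:max}.}
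We prove (a) and (b) by induction on $|V|$, for all $Q$ and $F$ at once. Then (c) follows from Lemma
\ref{lem:insert}. For $V=\emptyset$ we have $\Xi_V=e^\Phi$ and $F_V=F$, so (a) holds and (b) is empty.

Let $i\in V$ and $V':=V\setminus i$, and suppose that (a) and (b) hold for all subsets of $V'$. Either
no polymer contains $i$, or exactly one does. Hence
\begin{equation}\label{eq:rec}
\Xi_V[F](Q)=\Xi_{V'}[F](Q)+\sum_{X:\,i\in X\subset V}\int\Xi_{V\setminus X}[F](Q\cup\pp)\,\pi_X(d\pp).
\end{equation}
Let $F$ be positive, and put $\phi:=F_{V'}(Q)$ and $\kappa:=\re\phi>0$. Fix $X$ and let $k:=|X|-1$.
Choose sets $V'=V_0\supset V_1\supset\dots\supset V_k=V\setminus X$ by removing one point at a time,
and put $\phi_l:=F_{V_l}(Q)$. By (b),
$$
|\Xi_{V_l}(Q)|\le2|\Xi_{V_{l-1}}(Q)|,\qquad|\phi_{l-1}-\phi_l|\le\tfrac12\re\phi_l .
$$
The second inequality gives $\re\phi_l\le2\re\phi_{l-1}$. So $\re\phi_l\le2^l\kappa$, and
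$|\phi_k-\phi|\le2^k\kappa$. We now apply \eqref{eq:insert} to $V\setminus X$. With
$R(\pp):=\Xi_{V\setminus X}(Q\cup\pp)/\Xi_{V'}(Q)$ we obtain
\begin{equation}\label{eq:two}
|R(\pp)|\le2^{|X|},\qquad|F_{V\setminus X}(Q\cup\pp)-\phi|\le\tfrac32\,2^{|X|}\kappa .
\end{equation}
Equation \eqref{eq:rec} with $F=1$, together with \eqref{eq:two} and \eqref{eq:KP}, gives
$$
\Big|\frac{\Xi_V(Q)}{\Xi_{V'}(Q)}-1\Big|\le\sum_{X\ni i}2^{|X|}\|\pi_X\|\le\frac12 .
$$
In particular $\Xi_V(Q)\ne0$. Next we apply \eqref{eq:rec} to $F-\phi$. The first term on the right
vanishes, and so
$$
(F_V(Q)-\phi)\,\frac{\Xi_V(Q)}{\Xi_{V'}(Q)}=\sum_{X:\,i\in X\subset V}\int R(\pp)\,
\big(F_{V\setminus X}(Q\cup\pp)-\phi\big)\,\pi_X(d\pp).
$$
By \eqref{eq:two} and \eqref{eq:KP} the right side has modulus at most $\kappa/4$. Hence
$|F_V(Q)-\phi|\le\kappa/2$. This proves (b). It also shows that $\re F_V(Q)\ge\kappa/2>0$, which
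proves (a).
\qed

\section{Limits of the Expansion Coefficients}\label{sec:graphs}

In this section we assume (H) and (D). All power series are formal, and constants may depend on the
order. For bounded $\zeta$, Mayer's formula \cite{R69} reads
\begin{equation}\label{eq:mayer}
\log Z_\Lambda(z\zeta)=\sum_{n\ge1}\frac{z^n}{n!}\sum_G\int_{\un\Lambda^n}
\prod_{kl\in G}\big(e^{-v(x_k,x_l)}-1\big)\prod_k\zeta(x_k)\,dx_k ,
\end{equation}
where $G$ runs over the connected graphs on $\{1,\dots,n\}$. We write
$$
e^{-v}-1=f-w,\qquad f:=(e^{-u}-1)e^{-w}+(e^{-w}-1+w).
$$
Since $u$ is bounded below and $w$ is bounded, (D) implies $|f(x,y)|\le C\br{q-q'}^{-d-\alpha}$. Also
$f(\bar x,\bar y)=f(x,y)$.

A diagram is a connected graph in which each edge is declared short or long. Its weight $\kappa_G$ is
the product of a factor $f$ for each short edge and a factor $-w$ for each long edge. Thus
\eqref{eq:mayer} is a sum over diagrams. A long edge whose removal disconnects the diagram is called a
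link. A diagram without links is called irreducible.

\begin{lemma}\label{lem:graphs}
Let $G$ be a diagram on $\{1,\dots,n\}$, with multiple edges allowed.
\begin{itemize}
\item[(i)] If a bounded function $\psi$ depends only on the particles on one side of a link, then
$\int_{\un\Lambda^n}\kappa_G\,\psi=0$.
\item[(ii)] If $G$ is irreducible, then
$$
\bar\kappa_G:=\prod_{kl\ {\rm short}}\br{q_k-q_l}^{-d-\alpha}\prod_{kl\ {\rm long}}\br{q_k-q_l}^{-d}
$$
is integrable over all positions but one.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Reverse all particles on the other side. The link changes sign, and all other factors are
unchanged.

(ii) Let $n\ge2$ and fix the positions. Let $R$ be the largest value of $\br{q_k-q_l}$ on the edges of
$G$, and choose an edge where it is attained. If this edge is long, it is not a link, and there is a
spanning tree $\mathsf T$ of $G$ which avoids it. If it is short, let $\mathsf T$ be any spanning tree.
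Since $\alpha\le d$, we have in both cases
$$
\bar\kappa_G\le R^{-\alpha}\prod_{kl\in\mathsf T}\br{q_k-q_l}^{-d}
\le\prod_{kl\in\mathsf T}\br{q_k-q_l}^{-d-\alpha/(n-1)} .
$$
The sum of the right side over all spanning trees is integrable.
\end{proof}

\begin{lemma}\label{lem:coeff}
Let $\varphi$ be as in Theorem \ref{thm:zero} (iii). Each Taylor coefficient at $z=0$ of
$$
|L\Omega|^{-1}\log Z_{L\Omega}(z)\qquad\text{and of}\qquad Z_{L\Omega}(z(1+\varphi))/Z_{L\Omega}(z)
$$
has a limit as $L\to\infty$, which does not depend on $\Omega$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:graphs} (i), only irreducible diagrams contribute to $\log Z_{L\Omega}(z)$. In the
variables $c_k:=q_k-q_1$, the integration over $q_1$, divided by $|L\Omega|$, gives the factor
$|\Omega|^{-1}|\bigcap_k(\Omega-c_k/L)|$. This factor is at most one and tends to one. The first claim
follows from Lemma \ref{lem:graphs} (ii) by dominated convergence.

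For the quotient it suffices to consider the coefficients of its logarithm. They are finite linear
combinations of integrals $\int\kappa_G\prod_{k\in\mathcal M}\varphi(x_k)$ over
$(L\Omega\times\mathcal S)^n$, where $\mathcal M$ is a nonempty set of vertices. By Lemma
\ref{lem:graphs} (i) we may assume that $\mathcal M$ meets both sides of every link. Adding a short
edge between any two vertices of $\mathcal M$ then gives an irreducible diagram $G'$. The positions of
the vertices in $\mathcal M$ are confined to a bounded set, on which the integrand is bounded by
$C\bar\kappa_{G'}$. So the integral over the whole space converges absolutely. It is the limit, because
$L\Omega$ eventually contains every bounded set.
\end{proof}

For the rest of this section we assume (P). We use the Ewald decomposition of Appendix A, in which
\begin{equation}\label{eq:ewald}
w(x,y)=\beta\mu^2\,\omega\cdot T(q-q')\,\omega',\qquad T(q):=-\nabla\nabla\frac{\erf|q|}{|q|}.
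\end{equation}
Convolution with this kernel is the operator $T=4\pi\Pi e^{\Delta/4}$. It is bounded on $L^r$ for
$1<r<\infty$. We define the formal power series
\begin{equation}\label{eq:chi}
\chi(z):=\frac{\beta\mu^2}3\sum_{n\ge1}\frac{z^n}{n!}\sum_{G\ {\rm irreducible}}
\int\kappa_G\,|\omega_1+\dots+\omega_n|^2\,\sigma(d\omega_1)\,dx_2\cdots dx_n ,
\end{equation}
where $q_1=0$. Its coefficients are finite by Lemma \ref{lem:graphs} (ii), they are real, and the first
term is $\beta\mu^2z/3$. The decomposition into chains in the next proof is that of the formal theory
\cite{ND71,HS74}.

\begin{lemma}\label{lem:chains}
As $L\to\infty$, each Taylor coefficient at $(z,\theta)=(0,0)$ of
$\log Z_{L\Omega}(ze^{\theta h_L})-\log Z_{L\Omega}(z)$ converges to the corresponding coefficient of
$\frac12\theta^2c(z)$, where
\begin{equation}\label{eq:c}
c(z):=\beta\sum_{m=0}^\infty\chi(z)^{m+1}\big(E,(-4\pi\Pi_\Omega)^mE\big).
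\end{equation}
\end{lemma}

\begin{proof}
Write $\Lambda=L\Omega$. For $\ell\ge1$ the coefficient of $z^n\theta^\ell$ is
\begin{equation}\label{eq:legs}
\frac1{n!\,\ell!}\sum_G\sum_{k_1,\dots,k_\ell=1}^n\int_{\un\Lambda^n}\kappa_G\,
h_L(x_{k_1})\cdots h_L(x_{k_\ell}).
\end{equation}
We call the factors $h_L$ legs. For $\ell=1$ the integrals vanish, by reversal of all particles. By
Lemma \ref{lem:graphs} (i) we may assume that there are legs on both sides of every link. Removing the
links splits $G$ into components, which the links join into a tree. Each component is irreducible,
because a long edge which is not a link lies on a cycle, and a cycle contains no link.

First let $\ell\ge3$. Let $G'$ be an irreducible diagram, and let $l_1,\dots,l_m$ be vertices of $G'$,
not necessarily distinct. We integrate first over a common translation of all positions and use
H\"older's inequality, and then we use Lemma \ref{lem:graphs} (ii). This gives
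\begin{equation}\label{eq:holder}
\Big|\int\kappa_{G'}\prod_{a=1}^m\omega_{l_a}\cdot g_a(q_{l_a})\Big|\le C\prod_{a=1}^m\|g_a\|_{r_a}
\qquad\text{if}\quad\sum_a\frac1{r_a}=1 ,
\end{equation}
for vector fields $g_a$, where the particles are integrated over $\un\Lambda$ and $C$ does not depend on
$\Lambda$. We take the component of $k_1$ as the root of the tree. Suppose that there are $j$ legs
beyond a given link, so that $1\le j\le\ell-1$. Integrating the link and everything beyond it gives a
factor $\omega_l\cdot g(q_l)$ at the near end $l$ of the link. We claim that
$\|g\|_{\ell/j}\le C\|E_L\|_\ell^j$. This follows by induction from the leaves. The reciprocal exponents
of the legs and of the further links of the component at the far end add up to $j/\ell$. By
\eqref{eq:holder} and duality, this component produces a field in $L^{\ell/j}$, and $T$ is bounded on
this space. Applying \eqref{eq:holder} once more at the root, we see that \eqref{eq:legs} is bounded by
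$$
C\|E_L\|_\ell^\ell=CL^{3-3\ell/2}\|E\|_\ell^\ell\to0 .
$$

Now let $\ell=2$. Then every link separates $k_1$ from $k_2$. So $(G,k_1,k_2)$ is a chain of
irreducible diagrams, each with an entry vertex and an exit vertex, in which the exit of each is joined
to the entry of the next by a long edge. Every such chain arises exactly once. Define a formal series
$\Theta_\Lambda$ of bounded operators on $L^2(\R^3;\C^3)$ by
$$
(g,\Theta_\Lambda g'):=\beta\mu^2\sum_{n\ge1}\frac{z^n}{n!}\sum_{G\ {\rm irreducible}}\ \sum_{k,l=1}^n
\int_{\un\Lambda^n}\kappa_G\,\big(\omega_k\cdot g(q_k)\big)\big(\omega_l\cdot g'(q_l)\big).
$$
The labels can be distributed over components of sizes $n_0,\dots,n_m$ in $n!/(n_0!\cdots n_m!)$ ways.
Hence, by \eqref{eq:field} and \eqref{eq:ewald}, the coefficient of $\theta^2$ is
\begin{equation}\label{eq:chain}
\frac\beta2\sum_{m=0}^\infty\big(E_L,\Theta_\Lambda(-T\Theta_\Lambda)^mE_L\big).
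\end{equation}
Only finitely many $m$ contribute to each order in $z$.

Let $\mathcal D_L$ be the unitary dilation $g\mapsto L^{-3/2}g(\cdot/L)$, so that $E_L=\mathcal D_LE$.
Then $\mathcal D_L^{-1}T\mathcal D_L=4\pi\Pi e^{\Delta/(4L^2)}$ converges strongly to $4\pi\Pi$. Up to a
constant factor, the term $(G,k,l)$ of $\mathcal D_L^{-1}\Theta_{L\Omega}\mathcal D_L$ maps $g$ to
$$
\int A(c)\,g(\cdot+c_l/L)\prod_{j=1}^n1_\Omega(\cdot+c_j/L)\prod_{j\ne k}dc_j,\qquad
A(c):=\int\kappa_G\,\omega_k\omega_l^T\,d\sigma^{\otimes n},
$$
where $c_j=q_j-q_k$. The matrix function $A$ is integrable. So these operators are uniformly bounded,
and by dominated convergence they tend strongly to $(\int A)1_\Omega$. Since $f$ and $w$ are rotation
invariant, $\int A$ commutes with all rotations, and hence equals $\frac13\Tr\int A$ times the identity.
Summing over $G,k,l$, we find that $\mathcal D_L^{-1}\Theta_{L\Omega}\mathcal D_L\to\chi(z)1_\Omega$
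strongly, in each order of $z$. Products of uniformly bounded, strongly convergent operators converge
strongly. Thus \eqref{eq:chain} converges to $c(z)/2$ in each order.
\end{proof}

\section{Main Theorems}\label{sec:main}

\noindent{\it Proof of Theorem \ref{thm:zero}.}
The functions $\Phi$ and $F^h$ of \eqref{eq:PhiF} are admissible. By \eqref{eq:bounds} and Lemma
\ref{lem:det}, the hypotheses of Theorem \ref{thm:max} hold, and
$$
Z_{\Lambda_V}(z)=\Xi_V(\emptyset),\qquad Z_{\Lambda_V}(ze^h)=\Xi_V[F^h](\emptyset).
$$
By parts (a) and (b) of that theorem, $Z_{\Lambda_V}(z)\ne0$ and
\begin{equation}\label{eq:ratio}
\big|Z_{\Lambda_V}(z)/Z_{\Lambda_{V\setminus i}}(z)-1\big|\le\tfrac12\qquad(i\in V\subset I).
\end{equation}
The function $Z_\Lambda(z)$ is a product of $N(\Lambda)$ such ratios. The principal logarithm of each is
analytic on $D_{z_0}$, vanishes at zero, and has modulus at most $\log2$. This proves (i). Part (c) and
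\eqref{eq:bounds} give (ii).

To prove (iii), let $Y\subset I$ be the set of cells on which $\varphi$ does not vanish identically. We
use \eqref{eq:poly} with $\zeta=z(1+\varphi)$ and $h=0$. Fix the polymers $\gamma_1,\dots,\gamma_r$ whose
supports $X_1,\dots,X_r$ meet $Y$. Let $\xi$ be the configuration which they form, and put
$t^2:=t(\xi)^2=\sum_at(\gamma_a)^2$. The other polymers lie in $V:=I\setminus(Y\cup\bigcup_aX_a)$, where
$\zeta=z$. The sum over them gives
$$
e^{-W(\xi,\xi)/2}\,Z_{\Lambda_V}(ze^{h_\xi}),\qquad h_\xi(x):=-W(x,\xi).
$$
The function $h_\xi$ is odd. Lemma \ref{lem:bilinear}, with one point $x_k$ in each of finitely many
cells, shows that $\|h_\xi\|\le Kt$. By (ii) and \eqref{eq:ratio}, the last expression therefore has
modulus at most $e^{Kt^2}2^{|Y|+\sum_a|X_a|}|Z_\Lambda(z)|$. The sets $X_a$ are disjoint and each contains
a point of $Y$. So by \eqref{eq:small}
$$
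\Big|\frac{Z_\Lambda(\zeta)}{Z_\Lambda(z)}\Big|\le2^{|Y|}\prod_{i\in Y}
\Big(1+\sum_{X\ni i}2^{|X|}\int e^{Kt(\gamma)^2}|\nu_X^\zeta|(d\gamma)\Big)\le3^{|Y|}.
$$
This proves (iii).
\qed

\medskip
\noindent{\it Proof of Theorem \ref{thm:limit}.}
Since $\Omega$ is bounded, $N(L\Omega)\le CL^d$. By Theorem \ref{thm:zero} (i) and (iii), both families
of functions are analytic on $D_{z_0}$ and bounded uniformly in $L$. Lemma \ref{lem:coeff} and Vitali's
theorem give the convergence and the independence of $\Omega$. For a cube we have
$N(L\Omega)/|L\Omega|\to1$. Hence $|p|\le\log2$, and Cauchy's estimate gives the bound on $b_n$. Finally
$b_1=1$, so $\rho(z)=zp'(z)=z+O(z^2)$ has an analytic inverse near zero. Thus $p$ is analytic in $\rho$
near zero.
\qed

\medskip
\noindent{\it Proof of Theorem \ref{thm:diel}.}
Hypotheses (H) and (D) are verified in Lemma \ref{lem:dipoles}. We have
$\|h_L\|^2\le\beta^2\mu^2L^{-3}N(L\Omega)\sup|E|^2$, which is bounded in $L$. The functions
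$R_L(z,\theta):=Z_{L\Omega}(ze^{\theta h_L})/Z_{L\Omega}(z)$ are holomorphic on $D_{z_0}\times\C$, and by
Theorem \ref{thm:zero} (ii)
\begin{equation}\label{eq:RL}
|R_L(z,\theta)|\le\exp\big(|\theta|^2\|h_L\|^2/(2K)\big).
\end{equation}
By Lemma \ref{lem:chains} and Vitali's theorem they converge locally uniformly to a holomorphic function
$R$, whose Taylor series is $\exp(\frac12\theta^2c(z))$. In particular $c(z)$ is the Taylor series of
$\partial_\theta^2R(z,0)$. So it converges on $D_{z_0}$, and $R=\exp(\frac12\theta^2c)$ everywhere.

We first choose for $E$ a nonzero, real, smooth, divergence free field with compact support in $\Omega$.
Then $\Pi E=0$, and \eqref{eq:c} becomes $c=\beta\chi\|E\|_2^2$. Hence the series \eqref{eq:chi} converges
on $D_{z_0}$. Moreover $\|h_L\|^2$ is a Riemann sum, which tends to $\beta^2\mu^2\|E\|_2^2$. As $\theta$ is
an arbitrary complex number, \eqref{eq:RL} implies $|c|\le\beta^2\mu^2\|E\|_2^2/K$. Therefore
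$$
|\varepsilon-1|=4\pi|\chi|\le4\pi\beta\mu^2/K\le\tfrac12 .
$$
Now let $E$ be arbitrary. Since $\|\Pi_\Omega\|\le1$, equation \eqref{eq:maxwell} has the unique solution
$P=\mathcal X_\Omega E$, and the Neumann series \eqref{eq:c} converges uniformly on $D_{z_0}$ to
$\beta(E,P)$. Setting $\theta=1$ we obtain \eqref{eq:response}.
\qed

\medskip
\noindent{\it Proof of Corollary \ref{cor:clt}.}
We apply \eqref{eq:response} to $E+\theta f/\beta$ and to $E$, and take the quotient. As
$\mathcal X_\Omega$ is symmetric, the Laplace transform of the polarization converges for all $\theta$ to
$$
\exp\Big(\theta\,(f,\mathcal X_\Omega E)+\frac{\theta^2}{2\beta}\,(f,\mathcal X_\Omega f)\Big).
$$
This implies the convergence in law and of the moments. The field inside a uniformly polarized ball is
$-\frac{4\pi}3P$. Thus $\Pi_\Omega f=f/3$ if $\Omega$ is a ball and $f$ is constant, and then
$\mathcal X_\Omega f=\frac3{4\pi}\frac{\varepsilon-1}{\varepsilon+2}f$. Summing over the three coordinate
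directions gives \eqref{eq:kirkwood}.
\qed

\section*{Appendix A: Verification of the Hypotheses}

\begin{lemma}\label{lem:fourier}
Let $w(x,y)=\omega\cdot\mathcal K(q-q')\,\omega'$, where $\omega,\omega'$ are unit vectors and
$\mathcal K$ is a continuous matrix function. If the Fourier transform of $\mathcal K$ is a function with
$\|\widehat{\mathcal K}(k)\|\le C(1+|k|^2)^{-d}$, then (H)(ii) holds.
\end{lemma}

\begin{proof}
Let $x_i=(q_i,\omega_i)$ and $y_i=(q_i',\omega_i')$ lie in $\un\Delta_i$. For finitely supported sequences
$a,b$ put $A(k):=\sum_ia_i\omega_ie^{ik\cdot q_i}$ and $A'(k):=\sum_jb_j\omega_j'e^{-ik\cdot q_j'}$. Then
$$
\Big|\sum_{i,j}a_ib_jw(x_i,y_j)\Big|\le C\int(1+|k|^2)^{-d}|A(k)|\,|A'(k)|\,dk .
$$
The function $(1+|k|^2)^{-d}$ and all of its derivatives are integrable, so its Fourier transform is
bounded by $C\br q^{-d-1}$. Hence
$$
\int(1+|k|^2)^{-d}|A(k)|^2dk\le C\sum_{i,j}|a_i||a_j|\br{i-j}^{-d-1}\le C\|a\|_2^2 .
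$$
The same holds for $A'$, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:dipoles}
Suppose that (P) holds. Define $w$ by \eqref{eq:ewald} and put $u:=v-w$. Then (D) holds, and (H) holds
for every sufficiently large $K$.
\end{lemma}

\begin{proof}
We may assume $\alpha\le3$. Condition (H)(i) is clear. We have
$\widehat T(k)=4\pi e^{-|k|^2/4}kk^T/|k|^2$, so Lemma \ref{lem:fourier} gives (H)(ii) for all large $K$.
The kernel $T$ is smooth and bounded by $C\br q^{-3}$. The dipole tensor in \eqref{eq:dip} is
$-\nabla\nabla|q|^{-1}$. It differs from $T$ by $O(r^{-3})$ for small $r$, and by an exponentially small
term for large $r$. This gives (D) and $C_u<\infty$. It also shows that for each $K$ there are positive
constants $a,c',C'$ such that
$$
u(x,y)-8K\,1_{\{r\le\sqrt3\}}\ge\phi(r):=
\begin{cases}c'r^{-3-\alpha},&r\le a,\\-C'r^{-3-\alpha},&r>a.\end{cases}
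$$
By Theorem \ref{thm:stable}, $\phi$ is stable with some constant $B'$. Two points of the same cell have
distance at most $\sqrt3$. Therefore $\sum_{k<l}u(x_k,x_l)\ge4K\sum_in_i(n_i-1)-B'n$, which is
\eqref{eq:super} with $B=4K+B'$.
\end{proof}

As a second example, consider hard spheres in $\R^3$ with unit spins and an interaction of RKKY type,
a multiple of $\omega\cdot\omega'\,r^{-3}\cos(ar)$ with $a>0$. Let $u$ be the hard core. It satisfies
(H)(iii) for every $K$, because the $n_i$ are bounded on configurations of finite energy. Let
$\mathcal K$ be the corresponding multiple of $\vartheta(r)r^{-3}\cos(ar)$, where $\vartheta$ is smooth,
vanishes near zero, and equals one outside the core. Up to a constant factor,
$$
\widehat{\mathcal K}(k)=\int_0^\infty\cos(ar)\,\psi_k(r)\,dr,\qquad
\psi_k(r):=\frac{\vartheta(r)}r\,\frac{\sin(|k|r)}{|k|r}.
$$
Since $|\psi_k'(r)|\le C(1+r)^{-2}$ uniformly in $k$, one integration by parts shows that
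$\widehat{\mathcal K}$ is bounded. For $|k|>2a$ we write the integrand in terms of
$\vartheta(r)r^{-2}\sin((|k|\pm a)r)$, and repeated integration by parts shows that
$\widehat{\mathcal K}$ decays faster than any power. Thus (H) and (D) hold, and Theorems \ref{thm:zero}
and \ref{thm:limit} apply.

\section*{Appendix B: Quoted Results}

The following tree bound is due to Procacci and Yuhjtman \cite{PY17}. We use the formulation of
Ueltschi \cite[Theorem 1]{U17}.

\begin{theorem}\label{thm:tree}
Let $X$ be a finite set. Let $U_{ij}=U_{ji}\in\R\cup\{+\infty\}$ and $b_i\in[0,\infty)$ satisfy
$\sum_{\{i,j\}\subset Y}U_{ij}\ge-\sum_{i\in Y}b_i$ for all $Y\subset X$. Then
$$
\Big|\sum_G\prod_{ij\in G}(e^{-U_{ij}}-1)\Big|\le e^{\sum_{i\in X}b_i}
\sum_{\mathsf T}\prod_{ij\in\mathsf T}\big(1-e^{-|U_{ij}|}\big),
$$
where $G$ runs over the connected graphs and $\mathsf T$ over the trees on $X$.
\end{theorem}

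In \cite{U17} the $U_{ij}$ are finite. Infinite values can be replaced by a large finite number, which
preserves the hypothesis, and one then passes to the limit.

The next statement is a special case of the stability criterion of Dobrushin, Fisher, and Ruelle, see
\cite[Section 3.2]{R69}.

\begin{theorem}\label{thm:stable}
Let $\phi$ be bounded below. Suppose that $\phi(r)\ge cr^{-d-\alpha}$ for small $r$ and
$\phi(r)\ge-Cr^{-d-\alpha}$ for large $r$, with $c,\alpha>0$. Then there is a $B'\ge0$ such that
$\sum_{k<l}\phi(|q_k-q_l|)\ge-B'n$ for all $n$ and all $q_1,\dots,q_n\in\R^d$.
\end{theorem}

We also use three classical facts. First, $\Pi$ is a matrix of products of Riesz transforms and is
therefore bounded on $L^r$ for $1<r<\infty$ \cite{S70}. Second, if $\phi$ is holomorphic on $D_1$ with
positive real part, then its Taylor coefficients of positive order are bounded by $2\re\phi(0)$
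(Carath\'eodory). This gives the Harnack inequality
\begin{equation}\label{eq:harnack}
|\phi(s)-\phi(0)|\le\frac{2|s|}{1-|s|}\,\re\phi(0).
\end{equation}
Third, a locally bounded sequence of holomorphic functions on a domain in $\C^m$ converges locally
uniformly if all Taylor coefficients at one point converge (Vitali's theorem).

\end{document}
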